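# Many-Party Coin Flipping in the Fail-Stop Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group of $n$ parties flips a common coin in $r$ rounds. All but one may collude and fall silent when it suits them. We study this problem in the information-theoretic fail-stop model, which covers protocols built from ideal commitments. The majority protocol has bias $O(n/\sqrt r)$, while the classical lower bound, $\Omega(1/\sqrt r)$, does not grow with $n$. We prove that every protocol has bias at least $\min\{1,n^{3/4}/\sqrt r\}$, up to logarithmic factors. For protocols that resolve uncertainty at an even pace, the exponent rises to one, so majority is optimal among them up to such factors. Our attacks conceal their aborts among random crashes.

## 1 Introduction

Suppose that $n$ parties want to settle a dispute with a coin toss, and that they have $r$ rounds of communication to do so. A party who dislikes where the toss is heading can walk away, and those who remain must still announce a result. How far can a coalition move that result just by choosing when its members leave?

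The majority protocol of Awerbuch, Blum, Chor, Goldwasser and Micali (1985) gives a benchmark. In each round, every remaining party reveals a random bit, and the parity of these bits is the coin of that round. The outcome is the majority of the $r$ coins. One abort alters one coin, which is worth about $1/\sqrt r$, so the bias is $O(n/\sqrt r)$.

Cleve and Impagliazzo (1993) showed that, against a computationally unbounded adversary, every protocol has bias $\Omega(1/\sqrt r)$. Their attack strikes once, and it leaves open whether the factor $n$ is needed. Repeating the attack is not straightforward. The adversary bases his decisions on the secrets of everyone except the honest party. The survivors may compare those decisions with the secrets they hold, work out whose secrets were never used, and rely on that party from then on.

Our first result is that no such defense prevents the damage from accumulating. Every protocol has bias at least
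$$
\frac{\min\{1,\;n^{3/4}/\sqrt r\}}{\log^{C}(nr)}
$$
for an absolute constant $C$. In particular, keeping the bias below a suitable inverse power of $\log n$ takes at least $n^{3/2}$ rounds.

Our second result concerns *steady* protocols, in which most of the uncertainty is resolved in steps of size $O(1/\sqrt r)$. The majority protocol is steady. Within this class we determine the optimal bias, $\min\{1,n/\sqrt r\}$, up to logarithmic factors. We fall short of this for arbitrary protocols, where the exponent of $n$ remains between $3/4$ and $1$.

Both results rest on one construction. We fix a process in which parties crash at random, at rates that depend only on the transcript. The adversary makes his aborts follow this process, except for a small tilt in the joint law of the transcript and the secrets. An abort lets him replace the departing party's secret by a fictitious one, which keeps the tilt under control over many aborts. We then show that the outcome itself is a sum of tilts of this kind.

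Section 2 sets out the model, Section 3 develops the attacks, and Section 4 derives the lower bounds. The longer proofs are in the appendices.

### Related Literature

Cleve (1986) proved that an efficient adversary can bias any protocol by $\Omega(1/r)$ when there is no honest majority. Using oblivious transfer, Moran, Naor and Segev (2009) matched this bound for two parties. Beimel, Omri and Orlov (2010), Alon and Omri (2016), Haitner and Tsfadia (2017), and Buchbinder, Haitner, Levi and Tsfadia (2017) obtained bias $o(1/\sqrt r)$ when the number of parties, or the excess of corrupted over honest parties, is small.

Two lower bounds are closest to ours. The first is that of Cleve and Impagliazzo (1993), whose model we adopt, along with their use of martingales and of the independence of the parties' secrets given the transcript. Khorasgani, Maji and Mukherjee (2019) refined it, and Maji and Wang (2020) extended it to the random oracle model. The second is that of Beimel, Haitner, Makriyannis and Omri (2018), who give an *efficient* attack with bias $\widetilde\Omega(1/\sqrt r)$ when $n\ge r^{\Omega(1)}$, and point out the remaining gap of a factor $n$. They also face the risk that an attack exposes the honest party, and address it with differential privacy. None of these bounds exceeds the order $1/\sqrt r$.

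Some of our tools have precedents. Haitner and Karidi-Heller (2020) study adaptive corruptions in the full-information model. They tilt distributions linearly in the martingale increment, group a party's messages by conditional variance, and treat large increments separately. We do the same, although their adversary can rewrite messages and ours can only withhold them. The device of mixing in enough noise to turn a signed kernel into a Markov kernel appears in Azrieli, Chambers, Healy and Lambert (2025, Proposition 1). Here, random crashes supply the noise.

## 2 Model

There are $n\ge2$ parties and $r$ rounds. Party $j$ holds a random *tape* $\omega_j$ taking finitely many values. The tapes are independent, and $\omega_{-j}$ denotes all tapes but that of $j$.

In each round, each active party sends a message, determined by its tape and by what it received in earlier rounds. A message may contain a broadcast part and private parts addressed to other parties. A party that *aborts* in round $t$ sends nothing from round $t$ on. A *schedule* specifies who aborts and when. At the end, each survivor outputs a bit, determined by its tape and by what it received. We require *agreement*: for all tapes and schedules, all survivors output the same bit.

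An *adversary* (he) selects an honest party $h$ (she) in advance and learns $\omega_{-h}$. In each round he sees her message, then decides which of the other parties abort in that round. He may randomize and has no computational limits. Parties follow the protocol until they abort.

**Definition 1.** The *bias* $\beta$ of a protocol is the supremum, over all adversaries, of $\lvert\Pr[h\text{ outputs }1]-1/2\rvert$.

Throughout, $nr$ exceeds a sufficiently large absolute constant, and
$$
q=\lceil\ln^2(nr)\rceil .
$$
The letter $C$ denotes absolute constants, and $o(1)$ terms vanish uniformly as $nr\to\infty$. A quantity is *negligible* if it is at most $(nr)^Ce^{-q}$. We often use Markov's inequality in the form $\Pr[|Z|>e\|Z\|_q]\le e^{-q}$.

## 3 Attacks Concealed in Crashes

### 3.1 Crash Processes

A *crash process* runs the protocol without an adversary, using auxiliary tosses of biased coins. Each round has two stages.

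1. For $j=1,\dots,n$, a *crash toss* for $j$ succeeds with a fixed probability $p_0$.
2. The parties take *turns* in order. In the turn of an active party $j$, a *mark toss* is made, then a crash toss for $j$. If $j$ is still active, its entire message is then recorded. Nothing happens in the turn of an inactive party.

A party aborts at its first successful crash toss. The *history* lists the tosses and messages so far. The success probabilities in the second stage may be any functions of the history. Marks have no meaning for the protocol. Expectations refer to the crash process unless we say otherwise.

Let $f$ be the common output if at least two parties survive, and $0$ otherwise.

**Lemma 1.** *Given the history at any time, the tapes are independent, and the law of $\omega_j$ is its prior conditioned on producing the recorded messages of $j$. Moreover, $f$ is a function of the final history.*

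*Proof.* The probability of a history given the tapes is a constant times a product of indicators, one per party. This gives the first claim. Given the final history, the outputs of two survivors are therefore independent. As they are always equal, they are constant. ∎

To describe what an adversary against $h$ knows, add a *preview* at the start of each round. It shows the message that $h$ would send in that round, if she is still active. Previews are not part of the history.

Call each preview, toss and message a *move*, counting empty ones, so that there are $r(4n+1)$ moves. Let $H_m$ be the history after move $m$. Let $\mathcal G^h_m$ be generated by $\omega_{-h}$, by $H_m$, and by the previews of $h$ so far. For a function $Z$ of the tapes and the current history, write
$$
\mathrm E_jZ=\mathrm E[Z\mid\omega_{-j},H_m].
$$
By Lemma 1, at any given move the operators $\mathrm E_1,\dots,\mathrm E_n$ commute.

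### 3.2 Tilting a Crash Process

Fix $\varepsilon>0$. The adversary will multiply the law of the crash process by $1+\varepsilon A$, where $A$ is built one move at a time.

**Definition 2.** A *tilt for $h$* is a $\mathcal G^h$-adapted sequence with $A_0=0$, $|A_m|\le(nr)^3$ and $\|A_m\|_q\le q^9$, such that each increment $a=A_m-A_{m-1}$ is of one of three types.

- **(i)** The increment is zero.
- **(ii)** Move $m$ is a toss, and $\mathrm E[a\mid\mathcal G^h_{m-1}]=0$.
- **(iii)** Move $m$ is a crash toss for a party $j\ne h$, with success probability $p$. The increment is $\mathcal G^h_{m-1}$-measurable, $\mathrm E_ja=0$ just before the toss, and $\varepsilon a\le p/2$ outside an event of probability at most $e^{-q}$.

We write $A$ for the last term of the sequence.

**Proposition 1.** *Suppose that $(nr)^{-2}\le\varepsilon\le q^{-14}$ and that the expected number of parties who crash is at most $n/q^{11}$. Then $|\mathrm Ef-1/2|\le\beta+o(1)$. If $A^h$ is a tilt for $h$, for each $h$, then*
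$$
\frac1n\sum_h\bigl|\mathrm E[fA^h]\bigr|\le\frac{2\beta}{\varepsilon}+o(1).
$$

The proof is in Appendix A. The main case is type (iii). Such an increment changes the conditional law of $\omega_j$ and leaves the law of everything else alone. The adversary produces it by letting $j$ continue slightly more often for some tapes and slightly less often for others. This can badly distort the law of $\omega_j$ in the event that $j$ aborts. In that event, however, the tape is never used again, and he can redraw it in his own records.

### 3.3 Messages of the Honest Party

Definition 2 gives the adversary no direct control over the messages of $h$. On average over $h$, he has such control anyway.

**Proposition 2.** *For each $h$, let $\xi^h_1,\dots,\xi^h_r$ be $\mathcal G^h$-martingale differences occurring at the $r$ previews. Suppose that*
$$
|\xi^h_t|\le4nr,\qquad\|\xi^h_t\|_q\le J,\qquad\Bigl\|\sum_t\xi^h_t\Bigr\|_q\le q^6 .
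$$
*If $p_0\ge40\varepsilon J/n$, then there are tilts $A^h$ with $\sum_hA^h=\sum_h\sum_t\xi^h_t$.*

The proof, in Appendix A, uses the identity
$$
\xi^h_t=(\xi^h_t-\mathrm E_j\xi^h_t)+\mathrm E_j\xi^h_t .
$$
An adversary against $h$ obtains the first term through aborts of $j$. The second term does not involve $\omega_j$, so an adversary against $j$ obtains it through aborts of $h$.

## 4 Lower Bounds on the Bias

### 4.1 Arbitrary Protocols

**Theorem 1.** *Every $n$-party, $r$-round protocol satisfies*
$$
\beta\ge\frac{\min\{1,\;n^{3/4}/\sqrt r\}}{\ln^C(nr)} .
$$

The proof is in Appendix B. It combines two kinds of attack, which the following examples isolate.

**Example 1 (Majority of parities).** In the majority protocol, the corrupted tapes say nothing about the outcome. All news comes from the honest party. The adversary must wait for her messages and react to them, as in Proposition 2.

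**Example 2 (Sum of votes).** Let every party broadcast a random sign in every round, and let the outcome be determined by the sign of the total. The honest party's messages now hardly matter. Instead, the adversary knows each corrupted party's total in advance, and can remove at the outset those whose totals he dislikes.

In general, we cut each party's messages into blocks, each of which moves the expected outcome by about $\theta$. There are at most about $n+1/\theta^2$ blocks. The part of a block that the adversary can predict is handled as in Example 2, at a total cost of about $\varepsilon\theta n+\varepsilon/\theta$ crashes.

At most $n$ blocks are open at any time, so one honest message changes his prediction of them by at most about $\theta\sqrt n$. These changes are handled as in Example 1, at a cost of about $\varepsilon\theta\sqrt n\,r$ crashes. Taking $\theta=n^{-1/4}r^{-1/2}$ balances the main costs, and a budget of $n$ crashes then allows $\varepsilon\approx n^{3/4}/\sqrt r$.

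**Corollary 1.** *Theorem 1 holds for protocols that use ideal commitments.*

*Proof.* Replace each commitment by a receipt from the sender, and each opening by the committed value. When parties deviate only by aborting, this changes no party's view. ∎

**Corollary 2.** *Let $s\le n/2$ and let $r$ exceed an absolute constant. An adversary who leaves at least $s$ parties honest can achieve the bound of Theorem 1 with $\lfloor n/s\rfloor$ in place of $n$.*

*Proof.* Split the parties into $\lfloor n/s\rfloor$ groups of size at least $s$, and treat each group as one party. ∎

### 4.2 Steady Protocols

Fix a party $h$ and a schedule under which she survives. Reveal $\omega_{-h}$ first, and then her messages one round at a time. Let $\Delta_0,\Delta_1,\dots,\Delta_r$ be the successive changes in the conditional expectation of the output.

**Definition 3.** A protocol is *$\gamma$-steady* if, for every such party and schedule,
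$$
\sum_{t=0}^r\mathrm E\bigl[(|\Delta_t|-\gamma)_+^2\bigr]\le\frac1{100}.
$$

**Theorem 2.** *If a protocol is $\gamma$-steady with $0<\gamma\le1/100$, then*
$$
\beta\ge\frac{\min\{1,\;n/(\gamma r)\}}{\ln^C(nr)} .
$$

The proof is in Appendix B.

In the majority protocol, $\Delta_0=0$ and $|\Delta_t|\le C/\sqrt{r-t+1}$. For fixed small $\alpha$ and large $r$, the last $\alpha r$ rounds carry variance $O(\sqrt\alpha)$. The protocol is therefore $O(1/\sqrt r)$-steady. By Theorem 2, no $O(1/\sqrt r)$-steady protocol improves on it by more than logarithmic factors.

### 4.3 Discussion

**On the remaining gap.** For an arbitrary protocol, our bound on the effect of one honest message is about $n^{1/4}/\sqrt r$. For an $O(1/\sqrt r)$-steady protocol it is about $1/\sqrt r$. This accounts for the factor $n^{1/4}$ between the two theorems. A protocol that beats majority by a power of $n$ would have to resolve a constant share of its uncertainty in unusually large steps. We do not know whether one exists in this model.

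**On computational assumptions.** Our adversary computes conditional laws of tapes given transcripts, which may be infeasible. The theorems therefore do not constrain protocols that rely on oblivious transfer. Nor do we claim an extension to the random oracle model.

## A Proofs of Section 3

We use four standard inequalities, for integers $q\ge2$ and martingales that start at zero.

- **(M1)** Multiplying the increments of a martingale by predictable factors in $[-1,1]$ multiplies its $L^q$ norm by at most $q$. The $L^q$ norms of a martingale and of its square function are within a factor $q$ of each other (Burkholder, 1988).
- **(M2)** A martingale whose increments are bounded by $b$, and whose conditional variances sum to $V$, has $L^q$ norm at most $Cq(\|V\|_q^{1/2}+b)$ (Hitczenko, 1990).
- **(M3)** If $V_k\ge0$ is adapted to a filtration $(\mathcal F_k)$ and $\mathrm E[\sum_{l\ge k}V_l\mid\mathcal F_k]\le1$ for all $k$, then $\|\sum_kV_k\|_q\le q$ (Garsia, 1973).
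- **(M4)** For any filtration $(\mathcal F_t)$ and any variables $Z_t$, $\|(\sum_t\mathrm E[Z_t\mid\mathcal F_t]^2)^{1/2}\|_q\le C\sqrt q\,\|(\sum_tZ_t^2)^{1/2}\|_q$ (Stein, 1970).

### A.1 Proof of Proposition 1

Fix $h$ and a tilt $A$ for $h$, and put $L_m=1+\varepsilon A_m$. Outside an event of negligible probability, $|A_m|\le q^{10}$ and $L_m\ge1/2$ for all $m$, and every increment of type (iii) satisfies $\varepsilon a\le p/2$. All these variables are polynomially bounded, so the exceptional event contributes a negligible amount to each expectation below.

Let $\sigma$ be the first move at which a crash toss for $h$ succeeds, or the last move if there is none. The *state* after move $m$ is $(\omega,H_{m\wedge\sigma})$. Let $\mu_m$ be the signed measure on states with density $L_{m\wedge\sigma}$ relative to the crash process.

The adversary keeps a copy of $\omega_{-h}$. He alters the copy of a tape only when its owner aborts or has aborted. In each round, after seeing the message of $h$, he simulates the moves of that round and aborts the parties who crash. If a crash toss for $h$ succeeds, he makes no further aborts, and $h$ simply continues. His state consists of $\omega_h$, his copies, and the simulated history. Its initial law is $\mu_0$.

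For each move, we give a transition that he can carry out and that maps $\mu_{m-1}$ to $\mu_m$, up to a negligible error in total variation norm. Write $L=L_{m-1}$ and $L'=L_m$. We use the following elementary fact. If $\varphi$ is a function on a finite probability space $(\Omega,P)$, and $\nu$ is the probability measure proportional to $\varphi_+P$ (arbitrary if $\varphi_+=0$), then
$$
\|(\mathrm E\varphi)\,\nu-\varphi P\|\le2\,\mathrm E\varphi_- . \tag{1}
$$

*Type (i).* He makes the move as the crash process does. There is no error.

*Type (ii).* He reweights the two outcomes of the toss in proportion to $L'_+$. Given the state, $L'$ has mean $L$. By (1), the error is at most $2\,\mathrm EL'_-$, which is negligible.

*Type (iii).* He lets the toss fail with the probability $c\in[0,1]$ that minimizes $|cL-(1-p)L'|$. If it succeeds, he redraws his copy of $\omega_j$ from its conditional law given the history, reweighted in proportion to $L'_+$.

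If $L\ge1/2$, $L'\ge0$ and $L'-L\le p/2$, then $0\le(1-p)L'\le L$. Hence
$$
\eta=\mathrm E\,|cL-(1-p)L'|
$$
is negligible. This is the error on the branch where the toss fails.

On the other branch, the density of $(\omega_{-j},H_{m-1})$ is $\mathrm E_j[(1-c)L]$. Since $\mathrm E_jL=\mathrm E_jL'$, it differs from $p\,\mathrm E_jL'$ by at most $\eta$ in $L^1$. By (1), the density after the redraw differs from $pL'$ by at most $\eta+2\,\mathrm EL'_-$, which is negligible.

These transitions use only $\mathcal G^h_{m-1}$ and the law in Lemma 1, so the adversary can implement them. Markov kernels do not increase the total variation norm, and there are $O(nr)$ moves. The law of his final state is therefore negligibly far from the measure with density $L_\sigma$.

The real output of $h$ is a function $g$ of that state, because the tapes of aborted parties play no further role. Thus $|\mathrm E[L_\sigma g]-1/2|\le\beta$ up to a negligible term. The zero tilt gives $|\mathrm Eg-1/2|\le\beta$. Subtracting,
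$$
|\mathrm E[A_\sigma g]|\le2\beta/\varepsilon+o(1). \tag{2}
$$

We have $g=f$ and $A_\sigma=A$ unless $h$ crashes or fewer than two parties survive. Averaged over $h$, the first event has probability at most $q^{-11}$. By Markov's inequality, the second has probability at most $2q^{-11}$. This gives the claim on $\mathrm Ef$. It also shows that replacing $A_\sigma g$ by $Af$ in (2) costs, on average over $h$, at most $6q^{10}q^{-11}+o(1)=o(1)$. ∎

### A.2 Proof of Proposition 2

In round $t$, take the operators $\mathrm E_j$ at the start of the round. By Lemma 1, the tosses of the first stage do not change them. At the first-stage toss for $j\ne h$, give $A^h$ the increment
$$
a^{h}_{t,j}=\frac{(\xi^h_t-\mathrm E_j\xi^h_t)+\mathrm E_h\xi^j_t}{n-1}.
$$
All other increments are zero. Summing over ordered pairs $(h,j)$ gives the required identity.

The term $\mathrm E_h\xi^j_t$ is a function of $\omega_{-h}$ and the history. The other terms depend on $\omega_h$ only through the previews. So the increment is known in $\mathcal G^h$ before the toss. The martingale property gives $\mathrm E_j\xi^j_t=0$, and since the operators commute, $\mathrm E_ja^h_{t,j}=0$. Also $\|a^h_{t,j}\|_q\le6J/n$. Hence, outside an event of probability $e^{-q}$,
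$$
\varepsilon a^h_{t,j}\le6e\,\varepsilon J/n\le p_0/2 .
$$
The increment is therefore of type (iii).

It remains to bound the partial sums. Clearly $|A^h_m|\le12nr^2\le(nr)^3$. For fixed $h\ne j$, the variables $\mathrm E_j\xi^h_t$ are again $\mathcal G^h$-martingale differences: they vanish if $h$ is inactive, and otherwise $\mathrm E_h\mathrm E_j\xi^h_t=0$. They are also conditional expectations of the $\xi^h_t$ along the filtration generated by $\omega_{-j}$ and the history at the start of each round. By (M1) and (M4), their partial sums have $L^q$ norm at most $Cq^{5/2}q^6$. Each $A^h_m$ is an average over $j$ of three partial sums obeying this bound, so $\|A^h_m\|_q\le q^9$. ∎

## B Proofs of Section 4

In both proofs we may assume that $\beta\le1/10$. Once its hypotheses are verified, Proposition 1 then gives $\operatorname{Var}f\ge1/5$.

### B.1 Proof of Theorem 1

Set
$$
\theta=n^{-1/4}r^{-1/2},\qquad\varepsilon=q^{-14}\min\{1,n^{3/4}/\sqrt r\},\qquad p_0=q^2\varepsilon\theta/\sqrt n .
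$$

**Step 1: The crash process.** The *record* is the list of messages and aborts so far. We define the second-stage probabilities as functions of the record, by backward induction over the turns $k=1,\dots,nr$.

Suppose they are defined for all turns after $k$. By Lemma 1, the conditional expectation of $f$ after turn $k$ is then a known function of the record. Let $j$ be the party of turn $k$, assumed active. Evaluate this function at the current record extended by the message of $j$, subtract its mean over that message, and call the result $\delta_k$. Thus $\delta_k$ is a function of the record and of $\omega_j$, and is defined whether or not $j$ then crashes. With expectations conditional on the history at the start of the turn, put
$$
V_k=\mathrm E\,\delta_k^2,\qquad u_k=\mathrm E\bigl[|\delta_k|\,\mathbf 1\{|\delta_k|>\theta\}\bigr]\le\min\{1,V_k/\theta\}.
$$
The turn is marked with probability $\pi_k=\min\{1,V_k/\theta^2\}$, except in round one, where $\pi_k=1$. The crash probability is
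$$
p_k=2\varepsilon u_k+q^2\varepsilon\theta\,\mathbf 1\{\text{turn }k\text{ is marked}\}\le\tfrac12 .
$$
Marks do not enter the rules of later turns, so the induction continues. For inactive parties, all these quantities are zero.

Let $M_m=\mathrm E[f\mid H_m]$. Its increment at the message of turn $k$ is $\delta_k$ if the message is sent, which has conditional probability at least $1/2$. The remaining variance of $M$ never exceeds $1/4$. Hence the conditional expectation of $\sum_{l\ge k}V_l$ at the start of turn $k$ is at most $1/2$, and (M3) gives
$$
\mathrm E\sum_kV_k\le\tfrac12,\qquad\Bigl\|\sum_kV_k\Bigr\|_q\le q. \tag{3}
$$
The expected number of parties who crash is therefore at most
$$
nrp_0+\frac\varepsilon\theta+q^2\varepsilon\theta\Bigl(n+\frac1{2\theta^2}\Bigr)\le4q^{-12}n ,
$$
where we used $\varepsilon\theta\sqrt n\,r=\varepsilon/\theta\le q^{-14}n$. So Proposition 1 applies.

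**Step 2: Splitting the outcome.** Split $\delta_k$ according to the events $\delta_k>\theta$, $\delta_k<-\theta$ and $|\delta_k|\le\theta$, and subtract from each piece its conditional mean. Call the results $\delta_k^+$, $\delta_k^-$ and $\delta_k^0$. Let $s_k$ indicate that the message of turn $k$ is sent. Then
$$
f-\mathrm Ef=K+U^++U^-+X, \tag{4}
$$
where $K$ is the sum of the increments of $M$ at tosses, $U^\pm=\sum_ks_k\delta_k^\pm$, and $X=\sum_ks_k\delta^0_k$.

By (M1), $K$ is a tilt for every $h$, with increments of types (i) and (ii). Hence
$$
|\mathrm E[fK]|\le2\beta/\varepsilon+o(1). \tag{5}
$$

**Step 3: Large increments.** Fix $h$. Place the increment $-\delta_k^+$ at the crash toss of each turn $k$ that belongs to a party $j\ne h$. It is known before the toss and is annihilated by $\mathrm E_j$. It is at most $u_k$, and $\varepsilon u_k\le p_k/2$, so it is of type (iii).

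The partial sums form a martingale if each party's message, sent or not, is revealed just before the crash toss of its turn. By (M2) and (3), they have $L^q$ norm at most $Cq^{3/2}$. We thus have a tilt. The same argument applies to the increments $+\delta_k^-$.

If $j$ crashes in turn $k$, the remaining history is independent of $\omega_j$ given the history so far. Hence $\mathrm E[f\delta_k^\pm]=\mathrm E[fs_k\delta_k^\pm]$. Each turn is counted for $n-1\ge n/2$ choices of $h$, so Proposition 1 gives
$$
|\mathrm E[fU^\pm]|\le4\beta/\varepsilon+o(1). \tag{6}
$$

**Step 4: Small increments.** Fix $h$, and let $X^h$ be the part of $X$ that comes from the other parties. By (M2) and (3), $\|X^h\|_q\le Cq^{3/2}$.

A *block* of party $j$ starts at a marked turn of $j$ and contains its turns up to, but excluding, its next marked turn. If move $m$ is a successful mark toss of some $j\ne h$, let $W_m$ be the sum of $s_k\delta_k^0$ over the block that it opens. Otherwise let $W_m=0$. Put $X^{(m)}=\sum_{l\le m}W_l$. Every active turn of round one is marked, so the last $X^{(m)}$ equals $X^h$.

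The block containing a turn is known before the message of that turn. Consequently, every combination of the $W_l$ with fixed coefficients in $[-1,1]$ is a martingale transform of $X^h$. By (M1), it has $L^q$ norm at most $Cq^{5/2}$.

Let $\Pi_m$ denote conditional expectation given $\mathcal G^h_m$, and define
$$
a_m=\Pi_mW_m,\qquad d_m=(\Pi_m-\Pi_{m-1})X^{(m-1)} .
$$
Telescoping gives
$$
\Pi_mX^{(m)}=\sum_{l\le m}a_l+\sum_{l\le m}d_l, \tag{7}
$$
and at the last move the left side is $X^h$. The $d_m$ are $\mathcal G^h$-martingale differences. They vanish at messages, because every message is already known in $\mathcal G^h$ when it is recorded.

**Lemma 2.** *For every move, $\|a_m\|_q\le Cq^{3/2}\theta$. At every preview, $\|d_m\|_q\le Cq^{3/2}\theta\sqrt n$.*

*Proof.* Starting from any fixed move, let $S_j$ be the sum of $\pi_k$ over the turns of $j$ that precede its next marked turn. Since $(1-\pi)e^\pi\le1$, the exponential of the running sum, set to zero when a mark occurs, is a supermartingale. Hence $\Pr[S_j\ge z]\le e^{-z}$, and $\|S_j\|_q\le q$.

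Each term $s_k\delta^0_k$ is bounded by $2\theta$ and has conditional variance at most $\min\{\theta^2,V_k\}\le\theta^2\pi_k$. The conditional variances in a block thus sum to at most $\theta^2(1+S_j)$. Now (M2) bounds $\|W_m\|_q$, and hence $\|a_m\|_q$.

At a preview, the past terms of $X^{(m-1)}$ cancel in $d_m$. Its future terms form a martingale whose conditional variances sum to at most $\theta^2\sum_jS_j$. This sum has $L^q$ norm at most $qn\theta^2$, and (M2) gives the second bound. ∎

**Lemma 3.** *We have $\|\sum_md_m\|_q\le Cq^4$.*

*Proof.* We use the dyadic decomposition of Rademacher and Menshov. Pad the moves so that their number is a power of two. For an interval $I$ of moves, put $\nabla_I=\sum_{m\in I}(\Pi_m-\Pi_{m-1})$ and $W_I=\sum_{l\in I}W_l$. Then
$$
\sum_md_m=\sum_{l<m}(\Pi_m-\Pi_{m-1})W_l=\sum_I\nabla_{I^+}W_{I^-},
$$
where $I$ ranges over dyadic intervals with left half $I^-$ and right half $I^+$.

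Restrict attention to the intervals of one length, and give them independent uniform signs $\chi_I$. Their contribution is the average over the signs of
$$
\Bigl(\sum_I\chi_I\nabla_{I^+}\Bigr)\Bigl(\sum_I\chi_IW_{I^-}\Bigr).
$$
The operator on the left has norm at most $Cq$ on $L^q$, by (M1). The variable on the right has norm at most $Cq^{5/2}$. There are at most $C\sqrt q$ lengths, which gives the bound. ∎

By (M1) and Lemma 3, the sum of the $d_m$ over any fixed set of moves has $L^q$ norm at most $Cq^5$. By (7), so does every partial sum of the $a_m$. Also $|a_m|,|d_m|\le4nr$. We now sort the terms of (7) into three families.

First, the $d_m$ at tosses form a tilt with increments of type (ii).

Second, the $d_m$ at previews satisfy the hypotheses of Proposition 2 with $J=Cq^{3/2}\theta\sqrt n$, by Lemma 2 and the choice of $p_0$.

Third, place each $a_m$ at the crash toss that follows mark toss $m$, and let $j$ be the party concerned. By Lemma 1, each term of $W_m$ has mean zero given $\omega_{-j}$ and the history preceding its message. So $w=\mathrm E[W_m\mid\omega,H_m]$ satisfies $\mathrm E_jw=0$. We obtain $a_m$ by averaging $w$ over $\omega_h$ given the history and previews, an operation that commutes with $\mathrm E_j$. Hence $\mathrm E_ja_m=0$.

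Moreover, $a_m$ vanishes unless the turn is marked, in which case $p_k\ge q^2\varepsilon\theta$. Lemma 2 then gives $\varepsilon a_m\le p_k/2$ outside an event of probability $e^{-q}$. The $a_m$ therefore form a tilt with increments of type (iii).

Apply Proposition 1 to the three families. Since $\frac1n\sum_hX^h=\frac{n-1}nX$, we get
$$
|\mathrm E[fX]|\le12\beta/\varepsilon+o(1). \tag{8}
$$

**Step 5: Conclusion.** Multiply (4) by $f$ and take expectations. By (5), (6) and (8),
$$
\tfrac15\le\operatorname{Var}f\le22\beta/\varepsilon+o(1).
$$
Hence $\beta\ge\varepsilon/120$. ∎

### B.2 Proof of Theorem 2

Set $\varepsilon=q^{-14}\min\{1,n/(\gamma r)\}$ and $p_0=80\varepsilon\gamma/n$, and let no second-stage toss succeed. The expected number of parties who crash is at most $80q^{-14}n$, so Proposition 1 applies. The resulting schedule $\tau$ is independent of the tapes.

Fix $h$ and consider the martingale $\mathrm E[f\mid\mathcal G^h_m]$. Let $D^h_0=\mathrm E[f\mid\omega_{-h}]-\mathrm Ef$, let $D^h_t$ be the increment at preview $t$, and let $K^h$ be the sum of the increments at tosses. The martingale does not move at messages, so
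$$
f-\mathrm Ef=K^h+\sum_{t=0}^rD^h_t .
$$
By (M1), $K^h$ is a tilt for $h$.

For a fixed schedule $\tau$, define $\Delta^\tau_t$ as in Section 4.2 with $f$ as the output, setting it to zero from the round in which $h$ aborts, if any. Future tosses are independent of the tapes. Hence $D^h_t$ is the conditional expectation of $\Delta^\tau_t$ given $\mathcal G^h$ just after preview $t$, or given $\omega_{-h}$ when $t=0$.

Definition 3 applies to the schedules under which $h$ and another party survive. If fewer than two parties survive, then $f=0$. If $h$ crashes, the $\Delta^\tau_t$ have total variance at most $1/4$. Jensen's inequality therefore gives
$$
\frac1n\sum_h\sum_{t=0}^r\mathrm E\bigl[(|D^h_t|-\gamma)_+^2\bigr]\le\frac1{100}+o(1). \tag{9}
$$

For $t\ge1$, truncate $D^h_t$ to $[-\gamma,\gamma]$, subtract the conditional mean, and call the result $\xi^h_t$. Then $|\xi^h_t|\le2\gamma$, and its conditional variance is at most that of $D^h_t$. By (M2) and (M3), $\|\sum_t\xi^h_t\|_q\le Cq^{3/2}$. Proposition 2 thus applies with $J=2\gamma$.

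The remainder $Z^h=D^h_0+\sum_{t\ge1}(D^h_t-\xi^h_t)$ has mean zero. By (9) and the orthogonality of martingale differences,
$$
\frac1n\sum_h\|Z^h\|_2\le\gamma+\frac1{10}+o(1).
$$
Also $|\mathrm E[fZ^h]|\le\|Z^h\|_2/2$. Applying Proposition 1 to the two families of tilts, we conclude that
$$
\tfrac15\le\operatorname{Var}f\le4\beta/\varepsilon+0.055+o(1),
$$
and so $\beta\ge\varepsilon/30$. ∎
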